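\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\les}{\lesssim}
\newcommand{\lep}{\lessapprox}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\pp}{\mathbf p}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Stability of $N$-soliton states of NLS in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In dimensions $n\ge3$ we prove that a sum of separating solitons of NLS is stable in $H^1$ for all distinct velocities, assuming only the classical conditions for orbital stability of each summand. We also show that the sum inherits asymptotic stability from its summands.
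\end{abstract}

\section{Introduction}

The equation
\begin{equation}\tag{NLS}
i\partial_t\psi+\tfrac12\Delta\psi+f(\psi)=0,\qquad f(z)=\beta(|z|^2)z,\qquad x\in\R^n,
\end{equation}
with real $\beta$, has localized traveling solutions as soon as the elliptic problem
\begin{equation}\tag{ENLS}
-\tfrac12\Delta\phi_\omega+\omega\phi_\omega=f(\phi_\omega),\qquad \omega>0,
\end{equation}
has a ground state, by which we mean a positive radial solution in $H^1$. Indeed,
\[
w(x;\sigma)=e^{i\theta+iv\cdot(x-y)}\phi_\omega(x-y),\qquad \sigma=(\theta,y,v,\omega),
\]
solves NLS when $v,\omega$ are constant, $\dot y=v$ and $\dot\theta=\omega+\frac12|v|^2$. These solutions are the solitons. A soliton is \emph{orbitally stable} if nearby solutions remain near it up to phase and translation. It is \emph{asymptotically stable} if they converge to a nearby soliton plus a free wave.

For one soliton the two notions rest on very different hypotheses. Orbital stability follows from the conservation laws and a convexity condition; see Cazenave and Lions \cite{CL}, Weinstein \cite{W1,W2}, and Grillakis, Shatah and Strauss \cite{GSS}. The theory of asymptotic stability, which goes back to Soffer and Weinstein \cite{SW}, Buslaev and Perelman \cite{BP} and Cuccagna \cite{Cu1}, requires detailed knowledge of the spectrum of the linearized operator. Nonzero eigenvalues (internal modes) were treated for moving solitons by Cuccagna \cite{Cu2} and Bambusi \cite{Bam}, under a Fermi golden rule. Such hypotheses are hard to verify. Even for pure powers, embedded eigenvalues were excluded in general only recently, by Kim \cite{Kim}.

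For several solitons there are two kinds of results. Rodnianski, Schlag and Soffer \cite{RSS} and Perelman \cite{Per} proved asymptotic stability for $n\ge3$. They assume that no soliton has an internal mode, an embedded eigenvalue or a threshold resonance, and that the perturbation is small in $L^1$ as well as in further norms. The associated linear charge transfer models are studied in \cite{RSS1,DSY}. Chen and Jendrej \cite{CJ} and Chen and Moutinho \cite{CMo} have since obtained conditional results of this kind for Klein--Gordon equations and for supercritical NLS on the line. On the other hand, Martel, Merle and Tsai \cite{MMT} proved orbital stability in $H^1$ for $n\le3$ by an energy method. They need no such spectral hypotheses, but require a nonlinearity that is flat at zero and sufficiently large relative velocities.

In this paper we remove both restrictions for $n\ge3$. Our main theorem gives orbital stability in $H^1$ for arbitrary distinct velocities, whatever eigenvalues or resonances the solitons may have. It covers nonlinearities that are cubic at the origin and, for $n\ge5$, the whole range between the mass-critical and the energy-critical power. We deduce that the sum is asymptotically stable whenever each summand is, so internal modes are allowed. Under the spectral hypotheses of \cite{RSS} we obtain scattering for perturbations that are merely small in $H^1$.

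The proof of the main theorem never uses the linearized flow. As in \cite{MMT}, the Lyapunov functional consists of the energy, localized momenta, and localized masses weighted by the frequencies $\omega_j$. The momentum part is monotone for all distinct velocities if space is partitioned by a convex function, a device due to Graf \cite{Gr}. The masses are the real difficulty. If $\omega_k>\omega_j$, radiation emitted by the $j$-th soliton and absorbed by the $k$-th increases the functional, and the conservation laws do not forbid repeated exchanges.

We show that the exchange is small for a geometric reason. A wave emitted from a ball of radius $\rho'$ can place only about $(\rho\rho'/t)^{n-1}$ of its mass in a ball of radius $\rho$ at distance $t$. What happens inside the balls is irrelevant. For $n\ge5$ plain dispersive decay suffices to exploit this. For $n=3,4$ we prove a Morawetz estimate in the accelerated frame of each soliton, which allows $\rho=t^{1/3}$. Dimension three is then exactly borderline, and we gain the missing power by making $\rho'$ slightly smaller.

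Two further ideas are borrowed. The splitting of Duhamel's integral into a distant and a recent past, and the fact that weak limits do not radiate, come from Tao \cite{Tao}. The passage from orbital to asymptotic stability through limit solutions follows Martel and Merle \cite{MM}. Exterior propagation estimates for a single center were developed by Liu and Soffer \cite{LS}.

The paper is organized as follows.

{\bf Section 2} states the results and the hypotheses.

{\bf Sections 3--5} set up the bootstrap, collect linear estimates, and show that the solution decays away from the solitons.

{\bf Sections 6 and 7} contain the Morawetz and space-time estimates.

{\bf Section 8} proves that the solitons exchange almost no mass, and {\bf Section 9} closes the bootstrap.

{\bf Sections 10 and 11} treat asymptotic stability and scattering.

\section{Statement of results}

Let $n\ge3$, $2^*=\frac{2n}{n-2}$ and $2_*=\frac{2n}{n+2}$. We assume that $f$ is $C^1$ as a map of $\R^2$, and that
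\begin{gather}
|Df(z)|\les W(z):=\begin{cases}|z|^{q_0},&|z|\le1,\\ |z|^{q_1},&|z|\ge1,\end{cases}\label{eq:W}\\
0<q_1<\frac4{n-2},\qquad q_0>\frac4n\ \text{ if } n\ge5,\qquad q_0>\frac5n\ \text{ if } n=3,4.\label{eq:q}
\end{gather}
A smooth $\beta$ with $\beta(0)=0$ has $q_0=2$. In particular, the nonlinearities of \cite[Theorem 2.1]{RSS} and of \cite{Per} are included. We fix frequencies $\omega_j$ and velocities $v_j$, $1\le j\le N$, and consider the data
\begin{equation}\label{eq:data}
\psi(0)=\sum_{j=1}^N w(\cdot\,;\gamma_j,D_j,v_j,\omega_j)+R_0,\qquad \|R_0\|_{H^1}\le\eps_0 .
\end{equation}
The hypotheses named in the theorems are spelled out after them.

\begin{theorem}\label{thm:1}
Assume \eqref{eq:W}, \eqref{eq:q} and the convexity condition, and let $0<c_*\le1$. There are $C,c,\nu_0>0$, independent of the $D_j$ and $\gamma_j$, with the following property. If the separation condition \eqref{eq:sep} holds and $\nu:=\eps_0+L^{-c}\le\nu_0$, then the solution with data \eqref{eq:data} exists for all $t\ge0$, and there are $C^1$ functions $\theta_j,y_j$ such that for all $t\ge0$
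\[
\Big\|\psi(t)-\sum_j w(\cdot\,;\theta_j(t),y_j(t),v_j,\omega_j)\Big\|_{H^1}
+\sum_j\Big(|\dot y_j-v_j|+\big|\dot\theta_j-\omega_j-\tfrac12|v_j|^2\big|\Big)\le C\nu .
\]
\end{theorem}

\begin{theorem}\label{thm:2}
Suppose in addition that each $\phi_{\omega_j}$ is asymptotically stable as a single soliton, and that $\nu$ is small enough.

{\rm(a)} There are parameters $\sigma_j(t)$, within $O(\nu)$ of those in Theorem~\ref{thm:1}, such that
\[
\lim_{t\to\infty}\Big\|\psi(t)-\sum_j w(\cdot\,;\sigma_j(t))\Big\|_{L^m}=0\qquad\text{for }2<m<2^* .
\]

{\rm(b)} Let $n\ge5$. Suppose that for some $\frac4n<q<\frac4{n-2}$ and $0<\vartheta\le\min(q,1)$ one has $|Df(z)|\les|z|^q$ and $|Df(z)-Df(z')|\les|z-z'|^\vartheta(|z|+|z'|)^{q-\vartheta}$. Then there are $\psi_+\in H^1$, constants $v_j^+,\omega_j^+$ and functions $\theta_j^+,y_j^+$ such that
\begin{equation}\label{eq:scat}
\lim_{t\to\infty}\Big\|\psi(t)-\sum_j w(\cdot\,;\theta^+_j(t),y^+_j(t),v^+_j,\omega^+_j)-e^{i\frac t2\Delta}\psi_+\Big\|_{H^1}=0 .
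\end{equation}
\end{theorem}

\begin{theorem}\label{thm:3}
In the setting of Theorem~\ref{thm:1}, let $\beta\in C^\infty([0,\infty))$ and impose the spectral assumption. If $\nu$ is small enough, then \eqref{eq:scat} holds in every dimension $n\ge3$.
\end{theorem}

{\bf Convexity condition:} The ground states form a $C^1$ family in $H^1$ over an open set $\mathcal O\subset(0,\infty)$ containing the $\omega_j$. For $\omega\in\mathcal O$, the operator $L_+=-\frac12\Delta+\omega-\beta(\phi_\omega^2)-2\beta'(\phi_\omega^2)\phi_\omega^2$ has exactly one negative eigenvalue, its kernel is spanned by the components of $\nabla\phi_\omega$, and $\partial_\omega\|\phi_\omega\|_2^2>0$. By \cite{W1,W2}, $\phi=\phi_\omega$ is then orbitally stable, and for all $h\in H^1$
\begin{equation}\label{eq:coer}
\int\tfrac12|\nabla h|^2+\omega|h|^2-\Re(\bar h\,Df(\phi)h)\ \ge\ c\|h\|_{H^1}^2-C|\la h,\phi\ra|^2-C|\Re\la h,\nabla\phi\ra|^2 .
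\end{equation}

{\bf Separation condition:} As in \cite{RSS}, we require
\begin{equation}\label{eq:sep}
|D_j+v_jt-D_k-v_kt|\ge L+c_*t\qquad\text{for all } t\ge0,\ j\ne k .
\end{equation}
Any solitons with distinct velocities satisfy this from some time on, with $L$ as large as we please.

{\bf Asymptotic stability of one soliton:} This means that every solution $U$ with $U(0)$ sufficiently close to $\phi_{\omega_j}$ in $H^1$ satisfies \eqref{eq:scat} with $N=1$ and $\omega^+\in\mathcal O$. Sufficient conditions that allow internal modes are given in \cite{Cu2,Bam}; see \cite{CM} for the formulation in $H^1$.

{\bf Spectral assumption:} Zero is the only eigenvalue of the complexification of $\mathcal A_j=i(\frac12\Delta-\omega_j+Df(\phi_{\omega_j}))$, and the edges of its essential spectrum are not resonances. Let $\Pi_j$ be the spectral projection that annihilates the root space of $\mathcal A_j$. By \cite{Cu1}, see \cite[Proposition 1.1]{Per}, one then has
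\begin{equation}\label{eq:locdec}
\big\|\la x\ra^{-s}e^{t\mathcal A_j}\Pi_j\la x\ra^{-s}\big\|_{2\to2}\les\la t\ra^{-n/2},\qquad s>n/2 .
\end{equation}
This assumption is used only in Theorem~\ref{thm:3}.

\begin{remark}
The exponent $4/n$ is the natural limit. If $\beta(s)=s^{q/2}$ near zero with $q<4/n$, there are solitons of arbitrarily small $H^1$ norm, so small data need not scatter. We fall short of the ideal statement in two respects. First, we do not reach $q_0=4/n$, nor the range $4/n<q_0\le5/n$ for $n=3,4$. Second, for $n=3,4$ we do not deduce \eqref{eq:scat}, or the convergence of $v_j(t)$ and $\omega_j(t)$, from the hypothesis of Theorem~\ref{thm:2} alone; we cannot exclude a slowly spreading cloud of positive mass around a soliton. Also, the decay rates of \cite{RSS,Per} have no analogue for $H^1$ data, and we do not treat the fast collisions allowed in those papers.
\end{remark}

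\section{Bootstrap assumptions}

We translate time so that the data are given at $t=L$, and rename the $D_j$ accordingly. Thus $|D_j+v_jt-D_k-v_kt|\ge c_*t$ for $t\ge L$, and $|v_j-v_k|\ge c_*$. Put $\kappa=c_*/100$ and $\phi_j=\phi_{\omega_j}$. The ground states and their gradients decay exponentially, and NLS is locally well posed in $H^1$ \cite{Caz}.

As long as $\psi$ stays near a sum of separated solitons, the implicit function theorem gives a decomposition
\[
\psi=\sum_j w_j+R,\qquad w_j=w(\cdot\,;\theta_j(t),y_j(t),v_j,\omega_j),\qquad
\Re\la R,\partial_\theta w_j\ra=\Re\la R,\partial_yw_j\ra=0,
\]
with $C^1$ parameters, $\|R(L)\|_{H^1}\les\eps_0$, and
\begin{equation}\label{eq:mod}
|\dot y_j-v_j|+\big|\dot\theta_j-\omega_j-\tfrac12|v_j|^2\big|\les\|R\|_{H^1}+e^{-ct};
\end{equation}
see \cite{W1,MMT}. Our bootstrap assumption is that this decomposition exists on $[L,T_*]$ and that
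\begin{equation}\label{eq:boot}
\|R(t)\|_{H^1}\le\eps\qquad\text{for }L\le t\le T_* .
\end{equation}
Here $\eps$ is a small constant, and $\eps_0$, $L^{-1}$ are small depending on $\eps$. It follows that $|y_j-D_j-v_jt|\les\eps t$ and $|y_j-y_k|\ge50\kappa t$ for $j\neq k$. We shall improve \eqref{eq:boot} to $\|R\|_{H^1}\les\nu$. By \eqref{eq:mod} and continuity, this proves Theorem~\ref{thm:1}.

{\bf Notation:} Constants do not depend on $\eps,\eps_0,L,D_j,T_*$. The letter $c$ denotes small positive constants, which may decrease from line to line; this includes the exponent in $\nu$. We write
\[
\LL=i\partial_t+\tfrac12\Delta,\qquad S(t)=e^{i\frac t2\Delta},\qquad d(t,x)=\min_j|x-y_j(t)| .
\]
The function $\chi$ is radial, $0\le\chi\le1$, $\sqrt\chi$ is smooth, $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$. We set $P_{\le K}=\chi(D/K)$, $P_{>K}=1-P_{\le K}$ and $\zeta_j=\chi((x-y_j(t))/\kappa t)$.

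The letter $T$ stands for one of the numbers $2^lL$, and $I=[T,t_1]$ with $t_1\le\min(2T,T_*)$. We write $A\lep B$ for $A\les(\log T)^CB$. A quantity is \emph{negligible} if it is $O(T^{-M})$ for every $M$. Mixed norms $L^pL^q$ are taken first in $x$ and then in $t$.

With $\pp=\Im(\bar\psi\nabla\psi)$, $B(s)=\int_0^s\beta$ and $G=\beta(|\psi|^2)|\psi|^2-B(|\psi|^2)$, the local conservation laws read
\begin{equation}\label{eq:cons}
\partial_t|\psi|^2+\dv\pp=0,\qquad
\partial_t\pp_k=-\partial_l\Re(\partial_k\psi\,\partial_l\bar\psi)+\tfrac14\partial_k\Delta|\psi|^2+\partial_kG .
\end{equation}

By \eqref{eq:q}, the open interval $\mathcal I=(\max(1,2/q_0),\,2^*/q_1)$ contains $n/2$, and it contains $2n/5$ if $n\le4$. Fix $2<a_1<2^*<a_2$ so close to $2^*$ that the numbers $(1/a_k'-1/a_l)^{-1}$ lie in $\mathcal I$, and put
\[
X=L^{a_1}+L^{a_2},\qquad X'=L^{a_1'}\cap L^{a_2'}\subset L^{2_*} .
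\]

\begin{lemma}\label{lem:hol}
Let $g$ range over a bounded subset of $L^2\cap L^{2^*}$, and let $m\in\mathcal I$. Then
\[
\|W(g)\|_m\les\|g\|_{L^2\cap L^{2^*}}^c,\qquad \big\|W(g)\min(1,|h|/|g|)\big\|_m\les\|h\|_X^c .
\]
If $g$ is bounded in $H^1$, then $\|f(g)\|_{X'}\les1$ and $\|f(g(\cdot+z))-f(g)\|_{X'}\les|z|^c$.
\end{lemma}

\begin{proof}
For small $\vartheta\ge0$ and $m'$ near $m$ we have $(W(s)s^{-\vartheta})^{m'}\les s^2+s^{2^*}$. This gives the first bound. For the second, split $h=h_1+h_2$ with $h_k\in L^{a_k}$, use $\min(1,|h|/|g|)\le\sum_k(|h_k|/|g|)^\vartheta$, and apply H\"older's inequality. The last two bounds follow from $|f(g)-f(g')|\les W(|g|+|g'|)|g-g'|$ and $\|g(\cdot+z)-g\|_{a_1}\les|z|^c\|g\|_{H^1}$.
\end{proof}

\section{Estimates for the free evolution}

We use four standard facts.

(F1) The Strichartz estimate \cite{KT}: on any time interval containing $t_0$,
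\[
\|\Phi\|_{L^\infty L^2\cap L^2L^{2^*}}\les\|\Phi(t_0)\|_2+\|\LL\Phi\|_{L^1L^2+L^2L^{2_*}} .
\]
A term in $\LL\Phi$ bounded by $\mathcal V|\Phi|$, with $\mathcal V$ small in $L^\infty L^{n/2}$, can be absorbed.

(F2) The dispersive estimate. It gives $\|S(\tau)\|_{X'\to X}\les\min(\tau^{-\alpha_1},\tau^{-\alpha_2})$ with $\alpha_k=n(\frac12-\frac1{a_k})$. This is integrable in $\tau>0$, since $\alpha_1<1<\alpha_2$.

(F3) Local smoothing \cite{CS}: $\|S(t)P_{>K}h\|_{L^2(\R\times\mathcal B)}\les(r/K)^{1/2}\|h\|_2$ for each ball $\mathcal B$ of radius $r$.

(F4) Nonstationary phase. If $\mathfrak m$ is a symbol of order zero supported in $|\xi|\le K$, where $K\gtrsim1$, then the kernel of $\mathfrak m(D)S(\tau)$ is $O(K^n|x|^{-M})$ for all $M$ when $|x|\ge2K|\tau|+1$.

\begin{lemma}\label{lem:past}
Let $\LL\Phi=F$ on $[L,t]$, where $\|\Phi(L)\|_{H^1\cap X'}\les1$, $\|F(s)\|_{X'}\les1$ and $\|F(s,\cdot+z)-F(s)\|_{X'}\les|z|^c$. Let $\Omega$ be at distance at least $r$ from $\supp F(s)$ for $s\ge t-\sqrt r$, and also from $\supp\Phi(L)$ if $L\ge t-\sqrt r$. Then $\|\Phi(t)\|_{X(\Omega)}\les r^{-c}$.
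\end{lemma}

\begin{proof}
We may assume that $r$ is large. In Duhamel's formula the times $s<t-\sqrt r$ contribute $O(r^{-c})$ by (F2). For the other times take $K=r^{1/4}$. We have $\|P_{>K}F(s)\|_{X'}\les K^{-c}$, so (F2) handles the high frequencies, and (F4) handles the low ones. The data are treated in the same way, using $\|S(\tau)P_{>K}\Phi(L)\|_{a_1}\les K^{-c}$.
\end{proof}

The next lemma quantifies the spreading of emitted waves. The source is not assumed small or square integrable in time; the gain comes from the bound on the mass of the wave.

\begin{lemma}\label{lem:far}
Let $t\in I$, $T^{1/4}\le\rho'\le\rho=T^{1/3}$ and $1\le K\le T^{1/4}$. Let $\LL\Phi=F$ on $[L,t]$, with $\|F\|_{L^\infty X'}\les1$ and $\|\Phi\|_{L^\infty L^2}\lep1$. Suppose that $F(s)$ is supported in $B(y_j(s),2\rho')$ and $\Phi(L)$ in $B(y_j(L),2\rho')$. If $|x_0-y_j(t)|\ge2\kappa t$, then
\[
\|P_{\le K}\Phi(t)\|_{L^2(B(x_0,2\rho))}\lep K^n(\rho\rho'/T)^{\frac{n-1}2}.
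\]
\end{lemma}

\begin{proof}
By a Galilean transformation we may assume that $v_j=0$. Then $y=y_j$ satisfies $|\dot y|\les\eps$, and $P_{\le K}$ becomes a multiplier supported in $|\xi|\les K$. By (F4), the frequencies $|\xi|\le\kappa/8$ contribute a negligible amount on $\mathcal B=B(x_0,2\rho)$. The rest is a sum of boundedly many functions $\Phi'=\mathfrak m(D)\Phi$. Here each $\mathfrak m$ is a symbol of order zero, and there is an orthonormal basis $\hat e_1,\dots,\hat e_n$ such that $\hat e_k\cdot\xi\ge c$ on $\supp\mathfrak m$ for all $k$. We shall use twice that multiplication by a smooth bump of scale $\rho'$ moves frequencies by at most $c/2$, up to a negligible error.

\emph{Step 1: the flux through a shell.} Let $g$ be smooth, supported in $3\le|r|\le6$, and equal to $1$ for $4\le|r|\le5$. Let $\Theta(r)=\int_0^rg^2$. Evaluate both functions at $\hat e_k\cdot(x-y(s))/\rho'$. Then
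\[
\frac d{ds}\int\Theta|\Phi'|^2=\frac1{\rho'}\big\la\hat e_k\cdot(D-\dot y)\,g\Phi',g\Phi'\big\ra+2\Im\la\Theta\,\mathfrak m(D)F,\Phi'\ra .
\]
The last term is negligible by (F4), because $\Theta$ vanishes within distance $\rho'$ of $\supp F$. The first term is at least $c\|g\Phi'\|_2^2/\rho'$, up to a negligible error. Hence $\int_L^t\|g\Phi'\|_2^2\,ds\lep\rho'$. The same argument applied to $\nabla\Phi'$ gives $\int_L^t\|g\nabla\Phi'\|_2^2\,ds\lep K^2\rho'$.

\emph{Step 2: a source on the shell.} Let $\Gamma$ be a smooth function of $(x-y(s))/\rho'$, equal to $1$ where $\max_k|\hat e_k\cdot(x-y)|\le4\rho'$ and to $0$ where this maximum exceeds $5\rho'$. Up to negligible errors in $L^2$, the function $(1-\Gamma)\Phi'$ has zero data and source $F'=-[\LL,\Gamma]\Phi'$. This source is supported in $B(y(s),C\rho')$, and Step 1 gives
\[
\|F'\|_{L^2L^1}\lep K\rho'^{\,(n-1)/2}.
\]
The frequencies of $F'$ are $O(K)$, up to a negligible error. So by (F4) the times $s>t-\tau_0$ contribute negligibly on $\mathcal B$, where $\tau_0=T/(C_1K)$ and $C_1$ is large. Note that $\tau_0\ge\rho^2$. By duality it now suffices to prove, for $h$ supported in $\mathcal B$, that
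\begin{equation}\label{eq:trace}
\int_L^{t-\tau_0}\sup_{|x'|\le C\rho'}\big|(S(s-t)h)(y(s)+x')\big|^2ds\les\tau_0^{-n}\,T\rho^{n-1}\|h\|_2^2 .
\end{equation}

\emph{Step 3: a trace inequality.} Put $\tau=t-s$ and $\xi(s)=(x_0-y(s))/\tau$. The explicit kernel of $S$ gives
\[
|(S(-\tau)h)(y(s)+x')|=(2\pi\tau)^{-n/2}\Big|\int e^{-iz\cdot\xi(s)}e^{-i(|z|^2-2z\cdot x')/2\tau}h(x_0+z)\,dz\Big| .
\]
Since $\tau\ge\rho^2$, Cauchy's estimates show that the second exponential equals $\sum_\alpha c_\alpha(z/2\rho)^\alpha$ with $|c_\alpha|\les2^{-|\alpha|}$, uniformly in $s$ and $x'$. The supremum in \eqref{eq:trace} is therefore at most the square of $C\tau_0^{-n/2}\sum_\alpha2^{-|\alpha|}|\hat h_\alpha(\xi(s))|$, where $h_\alpha(z)=(z/2\rho)^\alpha h(x_0+z)$.

Choose the first coordinate axis along $x_0-y(t)$. Then
\[
\dot\xi_1(s)\ge\tau^{-2}\big(|x_0-y(t)|-C\eps t\big)\gtrsim T^{-1}.
\]
Cauchy--Schwarz in the transversal variables and Plancherel in the first one yield
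\[
\int|\hat h_\alpha(\xi(s))|^2ds\les T\int\sup_{\xi_\perp}|\hat h_\alpha(\xi_1,\xi_\perp)|^2d\xi_1\les T\rho^{n-1}\|h\|_2^2 .
\]
Summing over $\alpha$ proves \eqref{eq:trace}.
\end{proof}

\section{Decay away from the solitons}

Let $u$ solve NLS with $u(L)=R(L)$. By (F1) and Lemma~\ref{lem:hol}, $u$ is global, it scatters in $H^1$, and
\begin{equation}\label{eq:u}
\|u\|_{L^\infty H^1}+\|u\|_{L^2W^{1,2^*}}+\|f(u)\|_{L^2W^{1,2_*}}\les\eps_0 .
\end{equation}
For $m\in\mathcal I$, the norm of $W(|\psi|+|u|)$ in $L^m(d\ge r)$ is as small as we wish if $r$ is large and $\eps$ is small. We put $b=\psi-u$.

\begin{lemma}\label{lem:b}
For $r\ge1$ and $L\le t\le T_*$ one has $\|b(t)\|_{X(d\ge r)}\les r^{-c}$.
\end{lemma}

\begin{proof}
Let $\mathcal N(r)$ be the supremum over $t$ of the left-hand side; it is bounded. Let $r$ be large, and let $\eta$ be a Lipschitz function of $d/r$, equal to $1$ for $d\le r/2$ and to $0$ for $d\ge3r/4$. Write $b=b_1+b_2$, where $b_1$ has data $\eta b(L)$ and $\LL b_1=-\eta(f(\psi)-f(u))$. Lemma~\ref{lem:past} gives $\|b_1\|_{X(d\ge r)}\les r^{-c}$. The data of $b_2$ are $O(e^{-cr})$ in $H^1$. Its source is bounded by $CW(|\psi|+|u|)|b|1_{d\ge r/2}$, and hence in $X'$ by a small multiple of $\mathcal N(r/2)$. By (F2) we obtain $\mathcal N(r)\le\frac12\mathcal N(r/2)+Cr^{-c}$, and the lemma follows by iteration.
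\end{proof}

At each point either $|\psi|\le2|u|$ or $|\psi|\le2|b|$, so that
\[
|G|\les W(\psi)|u|^2+W(\psi)\min(1,|b|/|\psi|)\,|\psi|^2 .
\]
Lemmas~\ref{lem:hol} and \ref{lem:b} therefore give, for any weight $H\ge0$,
\begin{equation}\label{eq:G}
\int_{d\ge r}H|G|\les\|H\|_\infty\|u\|_{2^*}^2+r^{-c}\|H^{1/2}\psi\|_{2^*}^2 .
\end{equation}

Next let $\eta=1-\sum_j\chi(20(x-y_j)/\kappa T)$. On $I$ we have $\LL(\eta\psi)=-\beta(|\psi|^2)\eta\psi+[\LL,\eta]\psi$. The commutator is $O(T^{-1})$ in $L^2$, and the potential is small in $L^{n/2}$ on $\supp\eta$. So (F1) yields
\begin{equation}\label{eq:cone}
\|\psi\|_{L^2(I;L^{2^*}(d\ge\kappa T/10))}\les1 .
\end{equation}

\section{Modulation equations at an intermediate scale}

This section is needed only for $n=3,4$. The velocity $\dot y_j$ is known only up to $O(\eps)$, which is too crude for a Morawetz estimate. We replace it by the mean velocity of the mass in a ball of radius $\rho$.

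\begin{prop}\label{prop:mor}
Fix $j$ and $T^{1/4}\le\rho\le T^{1/3}$. There are $C^1$ functions $Y,V:I\to\R^n$ with $|Y-y_j|\le\rho/16$ such that, with $e=\dot Y-V$ and $\nabla_V=\nabla-iV$,
\[
\int_I\Big(|\dot V|+\frac{|e|^2}\rho+\int_{\rho/4\le|x-Y|\le4\kappa T}\frac{|\nabla_V\psi|^2}{|x-Y|}\,dx\Big)dt\lep\frac T{\rho^3}.
\]
\end{prop}

\begin{proof}
Write $z=x-Y$, $r=|z|$, $\chi_\rho=\chi(z/\rho)$, $\Sigma=\{\rho\le r\le2\rho\}$ and $\pp_V=\pp-V|\psi|^2$. We define $Y$ and $V$ by
\begin{equation}\label{eq:YV}
\int z\chi_\rho|\psi|^2=0,\qquad\int\chi_\rho\,\pp_V=0 .
\end{equation}
At $Y=y_j$ the first integral is $O(\eps\rho)$. For $|Y-y_j|\le\rho/16$ its derivative in $Y$ is $-\|\phi_j\|_2^2\,\mathrm{Id}+O(\eps)$. So $Y$ is well defined and $C^1$, and so is $V$, with $|V|\les1$. The $L^2$ norm of $\psi$ on $\{\rho/8\le r\le8\kappa T\}$ is at most $2\eps$.

Let $\mathcal T_{kl}=\Re\big((\nabla_V\psi)_k\overline{(\nabla_V\psi)_l}\big)$. For a scalar $h(z)$ and a vector field $A(z)$, \eqref{eq:cons} gives
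\begin{align}
\frac d{dt}\int h|\psi|^2&=\int\nabla h\cdot(\pp_V-e|\psi|^2),\label{eq:m1}\\
\frac d{dt}\int A\cdot\pp_V&=\int\partial_lA_k\,(\mathcal T_{kl}-e_l\,\pp_{V,k})-\int\dv A\;G-\frac14\int\Delta\dv A\,|\psi|^2-\dot V\cdot\int A|\psi|^2 .\label{eq:m2}
\end{align}
Differentiating \eqref{eq:YV} by means of these identities, we obtain the modulation equations
\begin{equation}\label{eq:eV}
|e|\les\eps\|\nabla_V\psi\|_{L^2(\Sigma)},\qquad
|\dot V|\les\rho^{-1}\|\nabla_V\psi\|^2_{L^2(\Sigma)}+\rho^{-3}+\rho^{-1}\int_\Sigma|G| .
\end{equation}

We now choose the Morawetz weight. With $p=10\log_2T$, let
\[
H(r)=\frac1r\,\frac{(4r/\rho)^p}{1+(4r/\rho)^p},\qquad g_1(r)=\int_0^rH=\frac1p\log\big(1+(4r/\rho)^p\big).
\]
Then $H\les\rho^{-1}$, $H\sim1/r$ for $r\ge\rho/4$, and $H\le T^{-10}$ for $r\le\rho/8$. Moreover $rH/p\le g_1\les rH\log T$ for $r\le T$. Let $g_0$ be smooth and nondecreasing, with $g_0=0$ on $[0,\frac12]$, $g_0'=1$ on $[1,2]$, and $g_0$ constant on $[3,\infty)$. Define a radial function $a$ by
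\[
a'(r)=g_0(r/\rho)+g_1(r)/\log T .
\]
The eigenvalues of $\nabla^2a$ are $a''$ and $a'/r$. Hence, for $r\le T$,
\[
|\nabla a|\les1,\qquad \frac H{\log^2T}\les\nabla^2a\les H,\qquad|\nabla^4a|\lep\rho^{-3},
\]
and $\nabla^2a\gtrsim\rho^{-1}$ on $\Sigma$. Also $|\nabla a|\le T^{-10}$ for $r\le\rho/8$.

Put $\tilde\chi=\chi(z/4\kappa T)$ and $Q(t)=\int\tilde\chi\,\partial_k\partial_la\,\mathcal T_{kl}$. Then
\[
Q\gtrsim\rho^{-1}\|\nabla_V\psi\|^2_{L^2(\Sigma)}+(\log T)^{-2}\int\tilde\chi H|\nabla_V\psi|^2 .
\]
We apply \eqref{eq:m2} with $A=\tilde\chi\nabla a$. The terms in which a derivative falls on $\tilde\chi$ are $O(T^{-1})$. By Cauchy--Schwarz for the form $\nabla^2a$ and by \eqref{eq:eV}, the term containing $e$ is at most $CQ^{1/2}\eps\rho^{-1/2}|e|\les\eps^2Q$. The last term of \eqref{eq:m2} is $O(\eps^2|\dot V|)$.

The nonlinear terms, including the one in \eqref{eq:eV}, are bounded by $C\int\tilde\chi H|G|$. Sobolev's inequality, applied to $e^{-iV\cdot x}(\tilde\chi H)^{1/2}\psi$, gives $\|(\tilde\chi H)^{1/2}\psi\|_{2^*}^2\lep Q+\rho^{-3}$. Since $d\ge\rho/16$ where $r\ge\rho/8$ and $\tilde\chi\neq0$, \eqref{eq:G} shows that
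\[
\int\tilde\chi H|G|\les\|u\|_{2^*}^2+T^{-c}Q+\rho^{-3}.
\]
Altogether, for small $\eps$ and large $L$,
\[
Q\le2\,\frac d{dt}\int A\cdot\pp_V+C\|u\|_{2^*}^2+C(\log T)^C\rho^{-3}.
\]
Integration gives $\int_IQ\lep T\rho^{-3}$. The bounds on $e$ and $\dot V$ then follow from \eqref{eq:eV}.
\end{proof}

\section{Space-time estimates}

For $n=3,4$ let $a_*=\frac{2n}{n-3}\le\infty$ and $Z=L^{2^*}+L^{a_*}$.

\begin{lemma}\label{lem:Z}
Let $n=3,4$ and $T^{1/4}\le\rho\le T^{1/3}$. Then $\|\psi\|_{L^2(I;Z(d\ge\rho))}\lep\Lambda:=(T\rho^{-3})^{1/2}$.
\end{lemma}

\begin{proof}
Fix $j$, and take $Y,V,e$ from Proposition~\ref{prop:mor}. In view of \eqref{eq:cone}, it suffices to prove the bound on each annulus $\mathcal R=\{r\le|x-Y|\le2r\}$ with $\frac78\rho\le r\le\kappa T$, since $O(\log T)$ of them cover what remains. Let $\eta$ be a smooth function of $|x-Y|/r$, equal to $1$ on $[0.9,2.1]$ and supported in $[0.7,3]$. Put
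\[
\mu(t)=\|\nabla_V\psi\|_{L^2(r/2\le|x-Y|\le4r)}+|e|+r^{-1},\qquad\text{so that}\quad\int_I\mu^2\lep r\Lambda^2 .
\]
For $|h|\le r/10$ let $\mathcal D_h\psi=e^{-iV\cdot h}\psi(\cdot+h)-\psi$ and $\Phi=\eta\mathcal D_h\psi$. We claim that
\begin{equation}\label{eq:Dh}
\|\Phi\|_{L^2(I;L^{2^*})}\lep\la h\ra^{1/2}\Lambda .
\end{equation}
Clearly $\|\Phi\|_2\les\min(1,|h|\mu)$, and
\[
\LL\Phi=-\eta\mathcal D_hf(\psi)+\big(\nabla\eta\cdot(\nabla_V-ie)+\tfrac12\Delta\eta\big)\mathcal D_h\psi+(\dot V\cdot h)\,\eta e^{-iV\cdot h}\psi(\cdot+h).
\]
By gauge invariance of $f$, the first term is bounded by a small potential times $|\Phi|$. The other two are $O(\mu/r+|h||\dot V|)$ in $L^2$.

Starting from the left, cut $I$ into intervals $I'$. Each ends as soon as its length reaches $r\la h\ra$, or $\int_{I'}|\dot V|$ reaches $\la h\ra^{-1}$, or $I$ ends. By (F1),
\[
\|\Phi\|^2_{L^2(I';L^{2^*})}\les\min_{I'}\|\Phi\|_2^2+\frac{\la h\ra}r\int_{I'}\mu^2+\la h\ra\int_{I'}|\dot V| .
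\]
On an interval of full length, the minimum is bounded by the second term. There are at most $1+\la h\ra\int_I|\dot V|$ other intervals, and on them the minimum is $O(1)$. Summation gives \eqref{eq:Dh}.

Let $\varphi_\ell$ be a standard mollifier supported in $B(0,\ell)$, and put $\psi^\ell(x)=\int\varphi_\ell(h)e^{-iV\cdot h}\psi(x+h)\,dh$ for dyadic $1\le\ell\le\ell_0$, where $r/200<\ell_0\le r/100$. By \eqref{eq:Dh}, the norm of $\psi-\psi^1$ in $L^2(I;L^{2^*}(\mathcal R))$ is $\lep\Lambda$. Next,
\[
|\psi^\ell-\psi^{2\ell}|(x)\les\ell^{-2n}\int_{|h|\le3\ell}\int_{|h'|\le\ell}|\mathcal D_h\psi(x+h')|\,dh'dh .
\]
Averaging in $h'$ maps $L^{2^*}$ to $L^{a_*}$ with norm $O(\ell^{-1/2})$. So by \eqref{eq:Dh} the norm of $\psi^\ell-\psi^{2\ell}$ in $L^2(I;L^{a_*}(\mathcal R))$ is $\lep\Lambda$. Finally $\|\psi^{\ell_0}\|_{a_*}\les r^{-3/2}$, which contributes $O(\Lambda)$.
\end{proof}

\begin{prop}\label{prop:ext}
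There is $0<\delta\le\frac1{12}$ such that, with $\rho_T=T^{1/3-\delta}$ for $n=3,4$ and $\rho_T=\kappa T/10$ for $n\ge5$,
\[
\|f(\psi)-f(u)\|_{L^2(I;L^{2_*}(d\ge\rho_T))}\les T^{-c}.
\]
\end{prop}

\begin{proof}
With $g=|\psi|+|u|$ we have $|f(\psi)-f(u)|\les(W(g)|b|/g)\,g$. By Lemmas~\ref{lem:hol} and \ref{lem:b}, the first factor is $O(T^{-c_0})$ in $L^{n/2}(d\ge T^{1/4})$ for some $c_0>0$. If $n\le4$, the same holds in $L^{2n/5}$. For $n\ge5$ we conclude by \eqref{eq:u} and \eqref{eq:cone}. For $n=3,4$ we have $\frac1{2_*}=\frac5{2n}+\frac1{a_*}$, so Lemma~\ref{lem:Z} gives the bound $\lep T^{-c_0+3\delta/2}$. Take $\delta=\min(c_0/3,1/12)$.
\end{proof}

This is the only place where $q_0>5/n$ is used.

\section{Decoupling of the masses}

For $T\le t<2T$ let $\chi_j=\chi((x-y_j(t))/\rho_T)$. We define the wave $\psi_j$ generated by the $j$-th soliton, and a remainder $\psi_0$, by
\[
\LL\psi_j=-\chi_jf(\psi),\qquad\psi_j(L)=\chi_jw_j(L),\qquad\psi_0=\psi-\sum_{j\ge1}\psi_j .
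\]
Thus $\LL\psi_0=-F_0$, where $F_0=(1-\sum_j\chi_j)f(\psi)$. By \eqref{eq:u}, Proposition~\ref{prop:ext} and (F1), on $[L,T_*]$ we have
\begin{equation}\label{eq:psi0}
\|F_0\|_{L^2L^{2_*}}+\|\psi_0\|_{L^\infty L^2\cap L^2L^{2^*}}\les\nu .
\end{equation}

\begin{lemma}\label{lem:psij}
Let $j\ge1$, $K\ge1$ and $\Omega_j=\{|x-y_j(t)|\ge\kappa t\}$. Then
\begin{gather}
\|\psi_j\|_{L^2(I;L^{2^*}(\Omega_j))}\lep1,\qquad\|\psi_j\|_{L^\infty(I;X(\Omega_j))}\les T^{-c},\label{eq:j1}\\
\|\psi_j\|_{L^\infty([L,t_1];L^2)}\lep1,\qquad\|P_{>K}\psi_j\|_{L^\infty(I;L^2)}\lep K^{-c}.\label{eq:j2}
\end{gather}
\end{lemma}

\begin{proof}
The bound in $X$ is Lemma~\ref{lem:past}. Let $\zeta=\chi(2(x-y_j)/\kappa t)$, which vanishes on $\Omega_j$. The function $\psi_j-\zeta\psi$ has data bounded in $H^1$, and
\[
\LL(\psi_j-\zeta\psi)=\zeta F_0-[\LL,\zeta]\psi,\qquad\|[\LL,\zeta]\psi\|_2\les t^{-1}.
\]
So (F1) and \eqref{eq:psi0} give the first bounds in \eqref{eq:j1} and \eqref{eq:j2}.

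For the high frequencies we consider each of the $O(\log T)$ intervals $[T',2T']$ with $T'\le T$. On such an interval the commutator is supported in a fixed ball of radius $CT'$ and is $O(T'^{-1/2})$ in $L^2L^2$. By the dual of (F3), it contributes $O(K^{-1/2})$. The norm of $P_{>K}(\zeta F_0)$ in $L^2L^{2_*}$ is $O(T'^{1/2}K^{-c})$ by Lemma~\ref{lem:hol}. It is also $O(K^{-1}+T'^{-c})$ by \eqref{eq:u} and Proposition~\ref{prop:ext}. The smaller of these bounds is $O(K^{-c})$. Finally $\|P_{>K}(\zeta\psi)\|_2\les K^{-1}$.
\end{proof}

\begin{lemma}\label{lem:pair}
If $\|g\|_{L^2(I;L^{2^*})}\lep1$ and $\|g\|_{L^\infty(I;X)}\les T^{-c}$, then $\int_I\int_{d\ge\rho_T}|f(\psi)||g|\les T^{-c}$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:ext} we may replace $f(\psi)$ by $f(u)$. Now
\[
|f(u)||g|\les W(u)\min(1,|g|/|u|)\,(|u|^2+|g|^2),
\]
and we apply Lemma~\ref{lem:hol} with $m=n/2$.
\end{proof}

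The next estimate bounds the mass that passes from one soliton to another.

\begin{prop}\label{prop:jk}
For $j\ne k$ one has $\big|\int_I\la\zeta_kf(\psi),\psi_j\ra\,dt\big|\les T^{-c}$.
\end{prop}

\begin{proof}
For a real cutoff $\Gamma$ and a function $g$, the identity $\frac d{dt}\la\Gamma\psi,g\ra=-i\la\LL(\Gamma\psi),g\ra+i\la\Gamma\psi,\LL g\ra$ gives
\begin{equation}\label{eq:ibp}
\Big|\int_I\la\Gamma f(\psi),g\ra\Big|\le2\sup_I|\la\Gamma\psi,g\ra|+\int_I|\la[\LL,\Gamma]\psi,g\ra|+\int_I|\la\Gamma\psi,\LL g\ra| .
\end{equation}
Let $K$ be a small positive power of $T$, to be fixed below. First take $\Gamma=\zeta_k$ and $g=P_{>K}\psi_j$. The last term is negligible by (F4), since $\zeta_k$ and $\chi_j$ have distant supports. By \eqref{eq:j2} the other terms are $\lep K^{-c}$. It remains to treat $g=P_{\le K}\psi_j$.

\emph{The case $n\ge5$.} Let $a'=\max(1,2/(1+q_0))$. Then $f(\psi)$ is bounded in $L^{a'}$, and $\|S(\tau)\|_{a'\to a}\les\tau^{-\alpha}$ with $\alpha=\frac n2\min(1,q_0)>2$. By (F4), the times $s>t-T/(C_1K)$ contribute negligibly to $g(t)$ on $\supp\zeta_k$ if $C_1$ is large. Hence $\|g(t)\|_{L^a(\supp\zeta_k)}\les(T/K)^{1-\alpha}$. The integral is therefore $O(T^{2-\alpha}K^{\alpha-1})$, which is $O(T^{-c})$ for a suitable $K$.

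\emph{The case $n=3,4$.} Apply Proposition~\ref{prop:mor} to the $k$-th soliton with $\rho=T^{1/3}$, and let $\Gamma=\chi((x-Y)/\rho)$. On $\supp\zeta_k$, the function $g$ differs negligibly from $P_{\le K}(1_{\Omega_j}\psi_j)$. Since $\zeta_k-\Gamma$ is supported in $\{d\ge\rho_T\}$, \eqref{eq:j1} and Lemma~\ref{lem:pair} give
\[
\int_I|\la(\zeta_k-\Gamma)f(\psi),g\ra|\les T^{-c}.
\]
For the rest we use \eqref{eq:ibp}, whose last term is again negligible. We have
\[
[\LL,\Gamma]\psi=\nabla\Gamma\cdot(\nabla_V-ie)\psi+\tfrac12\Delta\Gamma\,\psi,
\]
so Proposition~\ref{prop:mor} gives $\|[\LL,\Gamma]\psi\|_{L^2(I;L^2)}\lep T^{-1/6}$. Lemma~\ref{lem:far}, with $\rho'=\rho_T$ and $x_0=Y(t)$, gives
\[
\|g(t)\|_{L^2(\supp\Gamma)}\lep K^nT^{-(\frac13+\delta)\frac{n-1}2}\le K^nT^{-\frac13-\delta}.
\]
Thus \eqref{eq:ibp} is $\lep T^{-\frac16}\,T^{\frac12}\,K^nT^{-\frac13-\delta}=K^nT^{-\delta}$. Take $K=T^{\delta/2n}$.
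\end{proof}

Let $\mathcal B_k=B(y_k(t),L^{c_1})$ with a small $c_1>0$, and let $M_k(t)=\int_{\mathcal B_k}|\psi|^2$.

\begin{prop}\label{prop:mass}
For $L\le t\le T_*$ one has
\[
-C\big(\nu^2+\|R(t)\|_2^2\big)\le M_k(t)-M_k(L)\le C\nu^2 .
\]
\end{prop}

\begin{proof}
Let $\Phi=\psi_k+\psi_0=\psi-\sum_{j\ne k,\,j\ge1}\psi_j$. Then $\LL\Phi=-\zeta_kf(\psi)-(1-\zeta_k)F_0$. Since $\la\zeta_kf(\psi),\psi\ra$ is real,
\[
\frac12\frac d{dt}\|\Phi\|_2^2=\sum_{j\ne k,\,j\ge1}\Im\la\zeta_kf(\psi),\psi_j\ra-\Im\la(1-\zeta_k)F_0,\psi_k\ra-\Im\la(1-\zeta_k)F_0,\psi_0\ra .
\]
On each interval $I$, the first two terms integrate to $O(T^{-c})$, by Proposition~\ref{prop:jk} and by \eqref{eq:j1} and Lemma~\ref{lem:pair} respectively. The total integral of the third is $O(\nu^2)$ by \eqref{eq:psi0}. Summing over dyadic $T$, we get
\[
\|\Phi(t)\|_2^2=\|\Phi(L)\|_2^2+O(\nu^2)=M_k(L)+O(\nu^2).
\]
By \eqref{eq:j1}, $\|\psi_j\|_{L^2(\mathcal B_k)}\les L^{nc_1/2}t^{-c}$ for $j\ne k$. This is $O(L^{-c/2})$ if $c_1$ is small, and the upper bound follows. The lower bound follows from the upper bounds for the other solitons, because the conserved mass equals $\sum_kM_k(t)+O(\|R(t)\|_2^2+L^{-1})$.
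\end{proof}

\section{Closing the bootstrap}\label{sec:close}

Let $\omega_*=\min_j\omega_j$ and $v_*=1+\max_j|v_j|$. Fix a constant $\lambda>0$ that is small compared with $\kappa$, $\omega_*/v_*$ and $1/v_*$. For a nonempty $\mathcal C\subset\{1,\dots,N\}$ let
\[
A_{\mathcal C}=\varphi_\lambda*\max_{j\in\mathcal C}\big(v_j\cdot y-\tfrac12|v_j|^2\big),
\]
with an even mollifier $\varphi_\lambda$ supported in $B(0,\lambda)$. This function is convex, and it equals $v_j\cdot y-\frac12|v_j|^2$ on $B(v_j,c_*/4)$ for $j\in\mathcal C$. Let $p_j$ be the mollified indicator of the set where the $j$-th term is maximal. Then $\nabla A_{\mathcal C}=\sum p_jv_j$, and $y\cdot\nabla A_{\mathcal C}-A_{\mathcal C}$ differs from $\frac12\sum p_j|v_j|^2$ by at most $\lambda v_*$. Jensen's inequality gives
\begin{equation}\label{eq:jen}
y\cdot\nabla A_{\mathcal C}-A_{\mathcal C}\ge\tfrac12|\nabla A_{\mathcal C}|^2-\lambda v_* .
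\end{equation}

Call $t$ critical if $\lambda t<|D_j-D_k|<t/\lambda$ for some $j,k$. The critical times form at most $N^2$ intervals whose endpoints have ratio $\lambda^{-2}$. So $[L,T_*]$ is the union of a bounded number of intervals $[t_a,t_b]$ of the following two types.

(i) $t_b\le2t_a$. In this case we let each class $\mathcal C$ be a single index $j$, and put $D_{\mathcal C}=D_j$ and $\Gamma_{\mathcal C}=\zeta_j$.

(ii) For all $j,k$, either $|D_j-D_k|\le\lambda t_a$ or $|D_j-D_k|\ge t_b/\lambda$. The first alternative is an equivalence relation. For each of its classes $\mathcal C$ we let $D_{\mathcal C}$ be one of the $D_j$, $j\in\mathcal C$, and put $\Gamma_{\mathcal C}=\chi((x-D_{\mathcal C})/v_*t_b)$.

In both cases the $\Gamma_{\mathcal C}$ have disjoint supports, $\Gamma_{\mathcal C}=1$ on $B(y_j,\kappa t)$ for $j\in\mathcal C$, and $|\nabla_{t,x}\Gamma_{\mathcal C}|\les t_b^{-1}$. On $[t_a,t_b]$ we set
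\[
\Psi_{\mathcal C}=tA_{\mathcal C}\Big(\frac{x-D_{\mathcal C}}t\Big),\qquad
\mathcal P(t)=\sum_{\mathcal C}\int\Gamma_{\mathcal C}\big(\nabla\Psi_{\mathcal C}\cdot\pp+\partial_t\Psi_{\mathcal C}\,|\psi|^2\big).
\]
The coefficients in $\mathcal P$ are bounded, and they are constant on each ball $B(y_j,\kappa t)$.

We differentiate $\mathcal P$ using \eqref{eq:cons}. With $y=(x-D_{\mathcal C})/t$, the terms that contain exactly two derivatives of $\Psi_{\mathcal C}$ and do not involve $G$ or derivatives of $\Gamma_{\mathcal C}$ add up to
\[
\frac1t\int\Gamma_{\mathcal C}\,\nabla^2A_{\mathcal C}(y)\big[(\nabla-iy)\psi,\overline{(\nabla-iy)\psi}\big]\ge0 .
\]
All other terms live on $\{d\ge\kappa t\}$, where \eqref{eq:G} applies. Hence
\begin{equation}\label{eq:mono}
\dot{\mathcal P}\ge-Ct_b^{-1}\|R\|_{H^1}^2-Ct^{-1}\|u\|_{2^*}^2-Ct^{-1-c}.
\end{equation}

Let $E=\int\frac12|\nabla\psi|^2-B(|\psi|^2)$ be the energy. Our Lyapunov functional is
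\[
\mathcal G=E+\omega_*\|\psi\|_2^2-\mathcal P+\sum_k(\omega_k-\omega_*)M_k
=\int\tfrac12|(\nabla-i\mathbf v)\psi|^2+\varpi|\psi|^2-B(|\psi|^2),
\]
where $\mathbf v=\sum\Gamma_{\mathcal C}\nabla\Psi_{\mathcal C}$ and the identity defines $\varpi$. These functions are bounded, $\mathbf v=v_k$ and $\varpi=\omega_k$ on $\mathcal B_k$, and $\varpi\ge\omega_*/2$ by \eqref{eq:jen}.

Each $w_k$ is a critical point of the functional with constant coefficients $v_k,\omega_k$. Let $\mathcal G_0$ be the sum of the critical values. Taylor expansion gives
\[
\mathcal G-\mathcal G_0=\int\Big(\tfrac12|(\nabla-i\mathbf v)R|^2+\varpi|R|^2-\sum_k\Re(\bar R\,Df(w_k)R)\Big)+o(\|R\|_{H^1}^2)+O(L^{-1}),
\]
where the coefficient in the $o$-term tends to zero with $\eps$ and $L^{-1}$. We localize the quadratic form by a quadratic partition of unity at scale $L^{c_1}$, and apply \eqref{eq:coer} on each $\mathcal B_k$. By the orthogonality conditions, the form is at least $c\|R\|_{H^1}^2-C\sum_k(\Re\la R,w_k\ra)^2$. Moreover,
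\[
2\Re\la R,w_k\ra=M_k(t)-\|\phi_k\|_2^2+O(\|R\|_2^2+L^{-1})=O(\nu+\|R\|_2^2)
\]
by Proposition~\ref{prop:mass}. Therefore
\[
c\|R\|_{H^1}^2-C\nu^2\le\mathcal G-\mathcal G_0\le C\|R\|_{H^1}^2+C\nu^2 .
\]
Since $\omega_k\ge\omega_*$, the conservation laws, \eqref{eq:mono} and Proposition~\ref{prop:mass} now yield
\[
\|R(t)\|_{H^1}^2\les\|R(t_a)\|_{H^1}^2+\nu^2+\frac1{t_b}\int_{t_a}^t\|R\|_{H^1}^2\,ds,\qquad t_a\le t\le t_b .
\]
By Gronwall's inequality, $\|R\|_{H^1}\les\|R(t_a)\|_{H^1}+\nu$ on $[t_a,t_b]$. The number of intervals is bounded, so $\|R\|_{H^1}\les\nu$ on $[L,T_*]$. This proves Theorem~\ref{thm:1}.\qed

\section{Asymptotic stability}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
(a) For a Schwartz function $h$, the dispersive estimate and the bound on $f(\psi)$ in $L^{a_2'}$ give
\begin{equation}\label{eq:weak}
\Big|\frac d{dt}\la\psi(t),S(t-t_0)h(\cdot-x_0)\ra\Big|\le C_h|t-t_0|^{-\alpha_2},\qquad\alpha_2>1,
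\end{equation}
uniformly in $t_0$ and $x_0$. In particular, $S(-t)\psi(t)$ has a weak limit $\psi_+$ in $H^1$.

Fix $j$, and let $t_l\to\infty$. Along a subsequence, $\psi(t_l+\tau,\cdot+y_j(t_l))$ converges weakly in $H^1$ for every $\tau\ge0$ to a solution $U(\tau)$ of NLS. This follows from the Arzel\`a--Ascoli theorem, Rellich's theorem, and uniqueness in $L^\infty H^1$ \cite{Caz}. By Theorem~\ref{thm:1}, $U(0)$ is within $O(\nu)$ of $e^{i\theta+iv_j\cdot x}\phi_j$ for some $\theta$. By hypothesis and Galilean invariance, $U(\tau)$ is a modulated soliton plus $S(\tau)U_++o(1)$ in $H^1$, for some $U_+$.

Put $h_l=h(\cdot-y_j(t_l))$. Integrating \eqref{eq:weak} from $t_l+\tau$ to $\infty$, we find
\[
\big|\la\psi(t_l+\tau),S(\tau)h_l\ra-\la S(t_l)\psi_+,h_l\ra\big|\le C_h\tau^{1-\alpha_2}.
\]
The second pairing tends to zero as $l\to\infty$. So $|\la U(\tau),S(\tau)h\ra|\le C_h\tau^{1-\alpha_2}$. As $\tau\to\infty$, the soliton drops out of this pairing because $\|S(\tau)h\|_\infty\to0$. We conclude that $U_+=0$.

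Thus $U(\tau)$ converges in $H^1$ to the orbit of a soliton. By orbital stability, applied backwards in time, $U(0)$ lies on that orbit. Its parameters are within $O(\nu)$ of $(\theta,0,v_j,\omega_j)$.

By Rellich's theorem, the convergence to $U(0)$ is strong in $L^m_{\rm loc}$ for $2<m<2^*$. Away from the solitons, $\|u(t)\|_m\to0$ because $u$ scatters. Also, $\|b(t)\|_{L^m(d\ge r)}\to0$ as $r\to\infty$, uniformly in $t$, by Lemma~\ref{lem:b} and the $H^1$ bound. So every sequence of times has a subsequence along which $\psi$ approaches a sum of $N$ solitons in $L^m$. This proves (a), with parameters independent of $m$ by interpolation.

(b) Under the stated conditions on $f$ and $n$, Tao \cite{Tao} proved the following for every solution that is bounded in $H^1$ for $t\ge0$. Each sequence $t_l\to\infty$ has a subsequence along which $\psi(t_l)-S(t_l)\psi_+$ is, up to $o(1)$ in $H^1$, a finite sum of translates of fixed functions, with mutually diverging translations. After passing to a further subsequence, the same is true of
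\[
\psi(t_l)-S(t_l)\psi_+-\sum_jw(\cdot\,;\sigma_j(t_l)).
\]
By (a) this tends to zero in $L^m$, so all its profiles vanish. Hence it tends to zero in $H^1$. It remains to show that the velocities $v_j(t)$ and frequencies $\omega_j(t)$ in $\sigma_j(t)$ converge.

Let $A=\varphi_\lambda*\max_j(\xi_j\cdot y+s_j)$, with $(\xi_j,s_j)$ close to $(v_j,-\frac12|v_j|^2)$. Form $\mathcal P$ as in Section~\ref{sec:close}, with $\Psi=tA(x/t)$ and no cutoff. For large $t$ the proof of \eqref{eq:mono} applies, and the first term on its right-hand side disappears on letting $t_b\to\infty$. So the bounded function $\mathcal P(t)$ has a limit. For the same reason, so does the corresponding quantity $\mathcal P_+(t)$ for the free wave $S(t)\psi_+$. Now
\[
\mathcal P(t)-\mathcal P_+(t)=\sum_j\big(s_j+\xi_j\cdot v_j(t)\big)\|\phi_{\omega_j(t)}\|_2^2+o(1).
\]
The $(\xi_j,s_j)$ range over an open set. Hence $\|\phi_{\omega_j(t)}\|_2^2$ and $v_j(t)$ converge, and so does $\omega_j(t)$ by the convexity condition.
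\end{proof}

\section{Scattering}

We now prove Theorem~\ref{thm:3}. In this section $o(1)$ denotes a quantity that tends to zero with $\nu$. Let $\mathfrak g_j(t)h=e^{i\theta_j+iv_j\cdot(x-y_j)}h(x-y_j)$, with the parameters of Theorem~\ref{thm:1}. The following lemma combines Beceanu's treatment of modulated linearized equations \cite{Bec} with the weak coupling of distant potentials used in \cite{Per}.

\begin{lemma}\label{lem:lin}
Let $Q\in L^2L^{2^*}$ solve $\LL Q+\sum_jDf(w_j)Q=F$ on a finite interval $[L,t_1]$, and put $Q_j=\mathfrak g_j^{-1}Q$. Then, uniformly in $t_1$,
\[
\|Q\|_{L^2L^{2^*}}\les\|Q(L)\|_2+\|F\|_{L^2L^{2_*}}+\sum_j\|(1-\Pi_j)Q_j\|_{L^2L^2}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the space with norm $\|\la x\ra^{-n-1}h\|_2$. By (F1) it suffices to bound the $Q_j$ in $L^2\mathcal X$. Let $Q^0$ solve $\LL Q^0=F$ with $Q^0(L)=Q(L)$. Then
\[
Q_j=\mathfrak g_j^{-1}Q^0+\sum_k\int_L^t\mathcal K_{jk}(t,s)Q_k(s)\,ds,\qquad
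\mathcal K_{jk}=i\,\mathfrak g_j(t)^{-1}S(t-s)\,\mathfrak g_k(s)Df(\phi_k).
\]
The norm of $\mathcal K_{jk}(t,s)$ on $\mathcal X$ is $O(\la t-s\ra^{-n/2})$. So the part with $t-s\notin[M^{-1},M]$ is small on $L^2\mathcal X$ if $M$ is large.

Let $M^{-1}\le t-s\le M$. By Theorem~\ref{thm:1}, $\mathcal K_{jj}(t,s)$ differs from $\mathcal K_j(t-s):=ie^{-i\omega_j(t-s)}S(t-s)Df(\phi_j)$ by a phase and a translation of size $O(M\nu)$. The explicit kernel shows that the difference has norm $O_M(\nu)$. For $j\ne k$ we split $S=SP_{>K}+SP_{\le K}$. By (F3) and Minkowski's inequality on time intervals of length $M$, the first part has norm $O_M(K^{-1/2})$ on $L^2\mathcal X$. By (F4), the norm of the second tends to zero as $L\to\infty$. Choosing first $M$, then $K$, then $\nu$, we obtain
\[
Q_j=h_j+\int_L^t\mathcal K_j(t-s)Q_j(s)\,ds,\qquad
\|h_j\|_{L^2\mathcal X}\les\|Q^0\|_{L^2L^{2^*}}+o(1)\sum_k\|Q_k\|_{L^2\mathcal X}.
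\]
The function $\tilde Q=Q_j-h_j$ has zero data and satisfies $\partial_t\tilde Q=\mathcal A_j\tilde Q+iDf(\phi_j)h_j$. So \eqref{eq:locdec} gives $\|\Pi_j\tilde Q\|_{L^2\mathcal X}\les\|h_j\|_{L^2\mathcal X}$. Since $1-\Pi_j$ is bounded on $\mathcal X$, it follows that
\[
\|Q_j\|_{L^2\mathcal X}\les\|h_j\|_{L^2\mathcal X}+\|(1-\Pi_j)Q_j\|_{L^2L^2}.
\]
Sum over $j$ and absorb the $o(1)$ term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
We now modulate all the parameters. By Theorem~\ref{thm:1} and the convexity condition, for all $t\ge L$ we can write
\[
\psi=\sum_j\tilde w_j+\tilde R,\qquad\tilde w_j=w(\cdot\,;\tilde\theta_j,\tilde y_j,\tilde v_j,\tilde\omega_j),\qquad\Im\la\tilde R,\partial_\sigma\tilde w_j\ra=0 .
\]
Here $\|\tilde R\|_{H^1}\les\nu$, and the new parameters are within $O(\nu)$ of the old ones. The usual modulation equations \cite{Per,RSS} give
\begin{equation}\label{eq:mod2}
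|\dot{\tilde\omega}_j|+|\dot{\tilde v}_j|+|\dot{\tilde y}_j-\tilde v_j|+\big|\dot{\tilde\theta}_j-\tilde\omega_j-\tfrac12|\tilde v_j|^2\big|\les\|\tilde R\|_{2^*}^2+e^{-ct}.
\end{equation}
The remainder satisfies
\[
\LL\tilde R+f(\psi)-\sum_jf(\tilde w_j)=-\sum_j\big(\LL\tilde w_j+f(\tilde w_j)\big),
\]
and the right-hand side is bounded in $W^{1,2_*}$ by the right-hand side of \eqref{eq:mod2}.

For $0\le s\le1$, the difference $Df(\sum_j\tilde w_j+s\tilde R)-\sum_jDf(w_j)$ is $o(1)$ in $L^{n/2}$. So $Q=\tilde R$ satisfies the equation of Lemma~\ref{lem:lin} with
\[
\|F\|_{2_*}\le o(1)\|\tilde R\|_{2^*}+Ce^{-ct}.
\]
By orthogonality, $\|(1-\Pi_j)Q_j\|_2\le o(1)\|\tilde R\|_{2^*}$. The lemma therefore gives $\tilde R\in L^2([L,\infty);L^{2^*})$.

Next,
\[
\nabla\Big(f(\psi)-\sum_jf(\tilde w_j)\Big)=Df(\psi)\nabla\tilde R+\sum_j\big(Df(\psi)-Df(\tilde w_j)\big)\nabla\tilde w_j .
\]
Since $Df$ is locally Lipschitz and satisfies \eqref{eq:W}, the last sum is $O(\|\tilde R\|_{2^*}+e^{-ct})$ in $L^{2_*}$. So $Q=\nabla\tilde R$ satisfies the equation of the lemma with
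\[
\|F\|_{2_*}\le o(1)\|Q\|_{2^*}+C\|\tilde R\|_{2^*}+Ce^{-ct}.
\]
An integration by parts gives $\|(1-\Pi_j)Q_j\|_2\les\|\tilde R\|_{2^*}$. Hence $\tilde R\in L^2W^{1,2^*}$ and $\LL\tilde R\in L^2W^{1,2_*}$ on $[L,\infty)$. By (F1), $S(-t)\tilde R(t)$ converges in $H^1$. By \eqref{eq:mod2}, $\tilde\omega_j$ and $\tilde v_j$ converge. This proves \eqref{eq:scat}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Bam} D. Bambusi, \emph{Asymptotic stability of ground states in some Hamiltonian PDEs with symmetry}, Comm. Math. Phys. 320 (2013).
\bibitem{Bec} M. Beceanu, \emph{New estimates for a time-dependent Schr\"odinger equation}, Duke Math. J. 159 (2011).
\bibitem{BP} V. Buslaev, G. Perelman, \emph{Scattering for the nonlinear Schr\"odinger equation: states that are close to a soliton}, St. Petersburg Math. J. 4 (1993).
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, 2003.
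\bibitem{CL} T. Cazenave, P.-L. Lions, \emph{Orbital stability of standing waves for some nonlinear Schr\"odinger equations}, Comm. Math. Phys. 85 (1982).
\bibitem{CJ} G. Chen, J. Jendrej, \emph{Asymptotic stability and classification of multi-solitons for Klein--Gordon equations}, arXiv:2301.10279.
\bibitem{CMo} G. Chen, A. Moutinho, \emph{Asymptotic stability of multi-solitons for 1d supercritical NLS}, arXiv:2509.03637.
\bibitem{CS} P. Constantin, J.-C. Saut, \emph{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. 1 (1988).
\bibitem{Cu1} S. Cuccagna, \emph{Stabilization of solutions to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 54 (2001).
\bibitem{Cu2} S. Cuccagna, \emph{On asymptotic stability of moving ground states of the nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. 366 (2014).
\bibitem{CM} S. Cuccagna, M. Maeda, \emph{A survey on asymptotic stability of ground states of nonlinear Schr\"odinger equations II}, arXiv:2009.00573.
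\bibitem{DSY} Q. Deng, A. Soffer, X. Yao, \emph{Endpoint Strichartz estimates for charge transfer Hamiltonians}, arXiv:1507.03870.
\bibitem{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).
\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss, \emph{Stability theory of solitary waves in the presence of symmetry I}, J. Funct. Anal. 74 (1987).
\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{Kim} T. Kim, \emph{Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.
\bibitem{LS} B. Liu, A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}, arXiv:2501.07732.
\bibitem{MM} Y. Martel, F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001).
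\bibitem{MMT} Y. Martel, F. Merle, T.-P. Tsai, \emph{Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations}, Duke Math. J. 133 (2006).
\bibitem{Per} G. Perelman, \emph{Asymptotic stability of multi-soliton solutions for nonlinear Schr\"odinger equations}, Comm. Partial Differential Equations 29 (2004).
\bibitem{RSS} I. Rodnianski, W. Schlag, A. Soffer, \emph{Asymptotic stability of $N$-soliton states of NLS}, arXiv:math/0309114.
\bibitem{RSS1} I. Rodnianski, W. Schlag, A. Soffer, \emph{Dispersive analysis of charge transfer models}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{SW} A. Soffer, M. Weinstein, \emph{Multichannel nonlinear scattering for nonintegrable equations}, Comm. Math. Phys. 133 (1990).
\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).
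\bibitem{W1} M. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).
\bibitem{W2} M. Weinstein, \emph{Lyapunov stability of ground states of nonlinear dispersive evolution equations}, Comm. Pure Appl. Math. 39 (1986).
\end{thebibliography}

\end{document}
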